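\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\E{{\mathbb E}}
\newcommand\x{{\bf x}}
\newcommand\eps{\varepsilon}
\newcommand\kf{k_{\rm F}}
\newcommand\ZF{Z^{\rm F}}
\newcommand\Tr{\mathop{\rm Tr}\nolimits}
\renewcommand\rho\varrho
\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}
\newtheorem{cor}{COROLLARY}

\begin{document}

\title{\bf The Excitation Spectrum of Dilute Bosons\\ in a Tube in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a three-dimensional Bose gas in a tube of fixed width has the low-energy spectrum of a Luttinger liquid in the thermodynamic limit, at every sufficiently small density. The interaction is any repulsive potential of finite range, hard spheres included, and it is not scaled with the particle number. On a ring of length $L$, the excitations with energy of order $1/L$ are persistent currents and free phonons, and there are no others. The phonon velocity equals the thermodynamic speed of sound $c$, and the finite-size correction to the ground state energy is $-\pi c/6L$. As a consequence, at large fixed coupling the low-lying excitation energies of a thin tube converge to those of the Lieb-Liniger model uniformly in the particle number.
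\end{abstract}

\section{Introduction}

Bosons in a narrow tube are usually described by the Hamiltonian of Lieb and Liniger \cite{LL,L},
\begin{equation}\label{ll}
H_{\rm 1d}=-\sum_{i=1}^N\partial_i^2+g\sum_{i<j}\delta(z_i-z_j)\,.
\end{equation}
This description was justified for the ground state energy by Lieb, Seiringer and Yngvason \cite{LSY}, and for excited states by Seiringer and Yin \cite{SY}. In \cite{SY} the particle number is fixed while the width of the tube tends to zero, and the errors are a fraction of the total energy. At fixed density the total energy is of order $N$, while the lowest levels have spacing of order $1/N$. These estimates therefore cannot resolve sound waves in a given tube once the tube is long. In this paper we determine the low-lying spectrum in that situation.

The expected answer is due to Haldane \cite{H1,H2}. Let $e(\rho)$ be the ground state energy per unit length at linear density $\rho$, and put
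\begin{equation}\label{ck}
c=\sqrt{2\rho\,e''(\rho)}\,,\qquad K=2\pi\rho/c\,.
\end{equation}
On a long ring the excited states should be labeled by a winding number $J\in\Z$ and by phonon occupation numbers $n_q$, $q\in\Z\setminus\{0\}$. Their excitation energies and momenta should be
\begin{equation}\label{hal}
\frac{2\pi c}{L}\Big(KJ^2+\sum_q|q|n_q\Big)\,,\qquad
\frac{2\pi}{L}\Big(JN+\sum_q q\,n_q\Big)\,.
\end{equation}
For (\ref{ll}), Lieb \cite{L} used the Bethe ansatz to show that the slope of the spectrum is the speed of sound (\ref{ck}). No exact solution is available in a tube. We shall prove (\ref{hal}) whenever $g/\rho$ exceeds a constant. For a given tube and a given interaction, this is the condition of small density.

The excitation spectrum of a Bose gas in the thermodynamic limit is a long-standing problem; see \cite{CDZ,S2}. Bogoliubov's formula has been proved in limits where the interaction weakens as $N$ grows \cite{S1,BBCS}. For dilute one-dimensional gases with general potentials, two terms of the ground state energy were found in \cite{ARS}. Closest to the present work in method are the renormalization group constructions for one-dimensional fermions with a weak, bounded interaction. These give anomalous decay of correlations \cite{BGPS} and Haldane's relations between exponents and response functions \cite{BM,BFM}. Finite-size corrections for perturbed Ising models were obtained by such methods in \cite{GM}. Our interaction is not weak, and the particles can pass each other in the transverse directions, so these results do not apply.

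The proof rests on two observations. First, inserting a length $s$ between consecutive particles leaves the relative motion unchanged, but divides $K$ by $(1+\rho s)^2$. A suitable $s$, which may be negative, therefore produces a system with $K=1$. Its large-scale limit consists of \emph{free} fermions, and so neither anomalous exponents nor the vanishing of a beta function have to be controlled. Second, at small density the Brownian paths that survive a close encounter are rare. They can be turned into a small local perturbation of a fermionic Gaussian integral, however singular the potential is.

The insertion of lengths is the classical solution of the hard rod gas \cite{G}. It was studied as a deformation of general gases in \cite{CD,J}. That a Luttinger liquid can be viewed as free fermions with irrelevant interactions was pointed out by Rozhkov \cite{R}, who used a different transformation.

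\section{Main Results}

Write $\x=(\x^\perp,z)\in\R^2\times(\R/L\Z)$. We consider the Hamiltonian
\begin{equation}\label{ham}
H=\sum_{i=1}^N\Big(-\Delta_i+r^{-2}V^\perp(\x_i^\perp/r)-\frac{e^\perp}{r^2}\Big)
+\sum_{i<j}a^{-2}v(|\x_i-\x_j|/a)\,,
\end{equation}
defined as a quadratic form on symmetric functions. The measurable potential $v$ takes values in $[0,\infty]$, and has finite range $R_v$ and scattering length $1$. The potential $V^\perp$ is locally bounded, and $V^\perp(y)/\ln|y|\to\infty$ as $|y|\to\infty$. Harmonic confinement is thus included. We denote by $e^\perp$ and $b>0$ the ground state energy and the normalized ground state of $-\Delta+V^\perp$ on $L^2(\R^2)$. As in \cite{LSY,SY}, the effective coupling is
\begin{equation}\label{defg}
g=8\pi a r^{-2}\|b\|_4^4\,.
\end{equation}

Let $E^k(N,L)$, $k=1,2,\dots$, be the eigenvalues of $H$, counted with multiplicity. Let $E^k(N,L;m)$ be those with total momentum $2\pi m/L$ in the $z$-direction. By the usual subadditivity argument, $e(\rho)=\lim E^1(N,L)/L$ exists for $N/L\to\rho<1/(aR_v)$ and is convex.

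\begin{thm}\label{thm1}
There is a constant $\gamma_0$, depending only on $v$ and $V^\perp$, such that the following holds for all $a\leq r$. The function $e$ is twice continuously differentiable on $(0,g/\gamma_0)$, with $e''>0$. As $N\to\infty$,
\begin{equation}\label{cas}
E^1(N,L)=L\,e(\rho)-\frac{\pi c}{6L}\big(1+o(1)\big)
\end{equation}
uniformly in $a$, $r$ and $\rho=N/L<g/\gamma_0$. Here $c$ is given by (\ref{ck}).
\end{thm}

For $m\in\Z$, consider all finitely supported sequences of occupation numbers with $\sum_q q\,n_q=m$. Let $w_1(m)\leq w_2(m)\leq\dots$ be the corresponding values of $\sum_q|q|n_q$, repeated according to multiplicity. In particular, $w_1(m)=|m|$.

\begin{thm}\label{thm2}
With the assumptions and the uniformity of Theorem~\ref{thm1}, the following holds.

{\rm (a)} For fixed $J,m\in\Z$ and $k\geq1$,
\begin{equation}\label{spec}
E^k(N,L;JN+m)-E^1(N,L)=\frac{2\pi c}{L}\big(KJ^2+w_k(m)+o(1)\big)\,.
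\end{equation}

{\rm (b)} For every $A$ there is a $B$ such that, for large $N$, each eigenvalue below $E^1(N,L)+Ac/L$ has momentum $2\pi(JN+m)/L$ with $|J|,|m|\leq B$.
\end{thm}

The errors vanish as $N\to\infty$ at \emph{fixed} $a$, $r$ and $\rho$. The theorems are thus exact at positive density, with $c$ and $K$ determined by the true three-dimensional equation of state. The proof also shows that $K\to1$ as $g/\rho\to\infty$.

Because of the uniformity, the limits $N\to\infty$ and $r\to0$ can be interchanged. Let $E^k_{\rm 1d}(N,L)$ be the eigenvalues of (\ref{ll}) on $\R/L\Z$.

\begin{cor}\label{cor1}
Fix $k\geq2$, and fix $g$ and $\rho$ with $g/\rho>\gamma_0$. If $r\to0$ and $a$ is determined by (\ref{defg}), then
\[
\sup_{N\geq1}\left|\frac{E^k(N,N/\rho)-E^1(N,N/\rho)}
{E^k_{\rm 1d}(N,N/\rho)-E^1_{\rm 1d}(N,N/\rho)}-1\right|\to0\,.
\]
\end{cor}

We add some comments on the scope of these results.

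\begin{itemize}
\item For a given tube and interaction the condition $a\leq r$ is no restriction, since it can be achieved by rescaling $V^\perp$. The scattering length may be comparable to the width of the tube.

\item Let $k=2\pi m/L$ with fixed $m\neq0$. The $f$-sum rule and (\ref{spec}) show that the ground state expectation of $|\sum_je^{ikz_j}|^2$ is at most $Nk^2/(c|k|)+o(1)=K|m|+o(1)$. In the ideal Bose gas it equals $N$.

\item We do not treat small or intermediate values of $g/\rho$, nor excitation energies of order one. We also make no claim about the decay of the one-particle density matrix.
\end{itemize}

Section~\ref{sect:rg} contains a result on perturbations of free fermions. Section~\ref{sect:col} introduces the inserted length and bounds the weight of collisions. The fermionic representation is derived in Section~\ref{sect:rep}, and its parameters are chosen in Section~\ref{sect:par}. The results above are proved in Section~\ref{sect:ev}.

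From now on the unit of length is such that $\rho=1/2$. Thus $L=2N$, and $g$ is large. We put $\kf=\pi/2$ and $\eps(k)=k^2-\kf^2$.

\section{Perturbations of Free Fermions}\label{sect:rg}

We show here that a small local perturbation affects only the bulk free energy, provided four numbers vanish. The scheme combines a finite range decomposition and a stable manifold argument, as in \cite{B}, with the usual fermionic power counting \cite{BGPS,GMR}.

Let $\beta\geq1$ and $\xi$ be integers, and let $\theta\in\R$. Consider functions of $x=(t,u)\in\Z\times\R$ with
\begin{equation}\label{bc}
f(t,u+L)=(-1)^{N-1}f(t,u)\,,\qquad f(t+\beta,u+\xi)=-e^{-i\theta}f(t,u)\,.
\end{equation}
The allowed momenta $k$ have distance at least $\pi/L$ from $\pm\kf$. Let $\T$ be the quotient of $\Z^2$ by the two periods in (\ref{bc}). We always assume that $|\beta-\lambda L|\leq1$ for a fixed $\lambda>0$, and that $L$ is large, depending on $\lambda$.

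For $p\in\R^3$ with $|p|\leq1/10$, let $T_p$ be the operator that multiplies $e^{ik_0t+iku}$ by $\exp(-ik_0+p_1-(1+p_2)\eps(k))$. Let $S$ have the symbol $e^{-ik_0}\zeta(k)$. Here $\zeta$ is the Fourier transform of a smooth, even, nonnegative function supported in $[-1/2,1/2]$, normalized by $\zeta(\kf)=1$. Put
\begin{equation}\label{defq}
Q_p=1-T_0-(1-T_p)(1+p_3S)\,.
\end{equation}
The free partition function is
\[
\ZF(\theta,\xi)=\det(1-T_0)=\prod_k\big(1+e^{i\theta+ik\xi-\beta\eps(k)}\big)\neq0\,.
\]
In the same way one finds $\det(1+p_3S)=1+O(L2^{-\beta})$. Let $\E$ be the Gaussian expectation of Grassmann fields $\psi,\bar\psi$ with covariance $(1-T_0)^{-1}$. For trace class $A$,
\begin{equation}\label{gauss}
\E\,e^{\bar\psi A\psi}=\det(1-T_0-A)/\ZF\,.
\end{equation}

\medskip\noindent{\it The covariance.}
In infinite volume the covariance is $\delta_{t,0}\delta(u)+G(x)$, with
\[
G(x)=\int\big(1_{t\geq1}-1_{|k|<\kf}\big)e^{iku-t\eps(k)}\frac{dk}{2\pi}
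=\sum_{\omega=\pm}e^{i\omega\kf u}G_\omega(x)\,.
\]
The $G_\omega$ can be chosen smooth on $\R^2$, with $G_-(t,u)=G_+(t,-u)=\overline{G_+(t,u)}$ and
\begin{equation}\label{symb}
|\partial^\alpha G_\omega(x)|\leq C_\alpha(1+|x|)^{-1-|\alpha|}\,.
\end{equation}
To see this, split the integral smoothly into neighborhoods of $\pm\kf$ and a remainder. The remainder decreases rapidly; interpolate it smoothly in $t$ and divide it equally between $\omega=\pm$. In the other two parts, replace $1_{t\geq1}$ by a smooth step between $t=0$ and $t=1$. Each derivative of $G_\omega$ then produces a factor vanishing at $\omega\kf$, or else falls on the step and leaves a rapidly decreasing function. The decay in $t$ follows from the factor $e^{-|t\eps(k)|}$, and the decay in $u$ from $|\alpha|+1$ partial integrations.

Let $M$ be large and $R_j=M^j$. Let $\chi$ be smooth and radial, with $\chi=1$ for $|x|\leq1$ and $\chi=0$ for $|x|\geq2$. We decompose the covariance into
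\[
\Gamma_0=\delta+G\,\chi(\cdot/R_1)\,,\qquad
\Gamma_{j,\omega}=G_\omega\big[\chi(\cdot/R_{j+1})-\chi(\cdot/R_j)\big]\quad(j\geq1)\,,
\]
and write $\E_j$ for the corresponding Gaussian convolutions. After $\E_0$ has been applied, the remaining fields are $\sum_\omega e^{i\omega\kf u}\psi_\omega$ and $\sum_\omega e^{-i\omega\kf u}\bar\psi_\omega$, with the two values of $\omega$ independent.

On the torus we periodize these covariances according to (\ref{bc}) and stop at a scale $j_*$. The last covariance, $G_\omega[1-\chi(\cdot/R_{j_*})]$, is periodized through its Fourier series. Put $\ell=\min\{L,\beta\}/10$. We take $j_*$ maximal with $R_{j_*}\leq c_\lambda L$, where $c_\lambda$ is so small that
\begin{equation}\label{last}
R_{j_*}\leq\ell/10\,,\qquad R_{j_*}\ln(L/R_{j_*})\leq\beta\,.
\end{equation}

\medskip\noindent{\it Norms.}
A \emph{cell} is a set $\{t\}\times[k-1/2,k+1/2]$ with $(t,k)\in\Z^2$. Let $h$ and $h_0$ be large. A \emph{normalized field} of scale $0$ is $\psi(f)/h_0$ or $\bar\psi(f)/h_0$, where $f$ is supported in one cell and $\|f\|_2\leq1$. For $j\geq1$ the normalized fields are
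\[
h^{-1}R_j^{1/2+|\alpha|}\partial^\alpha\psi_\omega(x)\,,\quad
h^{-1}R_j^{1/2+|\alpha|}\partial^\alpha\bar\psi_\omega(x)\,,\qquad x\in\R^2,\ |\alpha|\leq2\,.
\]
We call $1/2+|\alpha|$ the \emph{dimension} of such a field.

For finite $X\subset\Z^2$, consider sums and integrals of monomials in normalized fields of scale $j$ that lie within distance $3R_j$ of $X$. Each monomial must contain equally many $\psi$ and $\bar\psi$. Expressions with the same antisymmetric kernels are identified. We let $|F|_j$ be the infimum of the total mass of the coefficients over all representations of $F$. This norm is complete and submultiplicative, and the product is commutative.

An \emph{interaction} is a translation covariant family $V=(V_X)$ of such elements. We also write $V$ for $\sum_XV_X$. It is \emph{symmetric} if it is covariant under $u\to-u$ and under complex conjugation; both operations exchange $\omega$ and $-\omega$. Let $d(X)$ be the least length of a connected set containing $X$, and put
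\[
\|V\|_j=R_j^2\sum_{X\ni0}|X|^{-1}e^{d(X)/R_j}\,|V_X|_j\,.
\]
The same definitions apply on $\T$. An interaction $V^\T$ on $\T$ is a \emph{version} of $V$ if $V^\T_X=V_X$ whenever $d(X)\leq\ell$.

We regard $\bar\psi Q_p\psi$ as an interaction, also denoted by $Q_p$. The part of its kernel leading from the cell $(t,k)$ to cells at position $k'$ is assigned to the rectangle with corners $(t,k)$ and $(t+2,k')$. The kernel is smooth and has Gaussian decay, so $\|Q_p\|_0\leq Ch_0^2|p|$.

\begin{lem}\label{lem:rg}
One can fix $M$, $h$, $h_0$ and $\delta_0>0$ with the following properties. On the symmetric interactions with $\|V\|_0\leq\delta_0$ there are a real function $f$ and a continuous function $\kappa$ with values in $\R^4$ such that, if $V^\T$ is a version of $V$ and $\|V\|_0,\|V^\T\|_0\leq\delta\leq\delta_0$, then, uniformly in $\theta$ and $\xi$:

{\rm (a)} If $\kappa=0$, then $\E\,e^{V^\T}=e^{\beta Lf}\big(1+O(\delta L^{-1/2})\big)$.

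{\rm (b)} If $\kappa_1=\kappa_2=\kappa_3=0$, $\beta=L$ and $\delta L^2\leq1$, then
\[
\E\,e^{V^\T}=e^{\beta Lf}-\kappa_4\,\Omega+O(\delta L^{-1/2}+\delta^2L^4)\,,
\]
where $\Omega$ depends only on $L$, $\theta$ and $\xi$.

{\rm (c)} There is a fixed invertible matrix ${\sf A}$ such that, for small $p$,
\[
|(\kappa_1,\kappa_2,\kappa_3)+{\sf A}p|\leq\tfrac12|{\sf A}p|+C\|V-Q_p\|_0\,.
\]
Moreover, $|\E F|\leq|F|_0$ on the torus.
\end{lem}

\begin{proof}
The constants are chosen in the order $M$, $h$, $h_0$, $\delta_0$. In Steps 1 and 2, $C$ is independent of all four, and $C_M$ depends only on $M$.

\smallskip\noindent{\it Step 1: one scale.}
By (\ref{symb}), $|\hat\Gamma_{j,\omega}(q)|\leq C_MR_j(1+R_j|q|)^{-10}$. The covariance of two normalized fields of scale $j\geq1$ is thus the scalar product of two vectors of length at most $C_M/h$, in the plane and on the torus. By Gram's inequality, the expectation of a product of $m$ such fields is at most $(C_M/h)^m$. A field that is not integrated has norm at most $M^{-1/2}$ at scale $j+1$. For $j=0$ the two corresponding numbers are $\|\Gamma_0\|^{1/2}/h_0$ and $2h/h_0$. Expanding each monomial, we obtain for large $h$ and $h_0$
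\begin{equation}\label{contr}
|\E_jF|_{j+1}\leq|F|_j\quad(j\geq0)\,,\qquad
|\E_jF-F|_{j+1}\leq C_Mh^{-1}|F|_j\quad(j\geq1)\,.
\end{equation}
The Fourier transform of the last covariance is bounded by $C|q|^{-1}(1+R_{j_*}|q|)^{-10}$, and the spatial component of $q$ is at least $\pi/L$ in absolute value. Its Gram vectors therefore have squared length at most $Ch^{-2}(1+\beta^{-1}R_{j_*}\ln(L/R_{j_*}))$, which is at most $1$ by (\ref{last}). So the last integration is a contraction too, and $|\E F|\leq|F|_0$.

Define $\mathcal T_jV$ by the cumulant series
\[
(\mathcal T_jV)_X=\sum_{n\geq1}\frac1{n!}\sum_{X_1\cup\dots\cup X_n=X}\E_j^{\rm T}(V_{X_1};\dots;V_{X_n})\,.
\]
Join $i$ and $i'$ by an edge if ${\rm dist}(X_i,X_{i'})\leq3R_{j+1}$. The moments of any subfamily factorize over its connected components. In this situation the cumulant is a linear combination of products of moments, and the absolute values of the coefficients sum to at most $2^{n-1}$ times the number of spanning trees \cite[Ch.~9]{FMN}. This statement is combinatorial, and so it holds in any commutative algebra.

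Put $a_i=1+d(X_i)/R_{j+1}$. At most $CR_{j+1}^2a_ia_{i'}$ translates of $X_{i'}$ are joined to $X_i$. If the graph is connected, then $d(X)\leq\sum_id(X_i)+3(n-1)R_{j+1}$. Cayley's formula gives
\[
\sum_{\rm trees}\prod_ia_i^{\deg i}=\prod_ia_i\,\Big(\sum_ia_i\Big)^{n-2}\leq(n-2)!\prod_ia_ie^{a_i}\,.
\]
Hence the term of order $n$, as an $n$-linear map from $\|\cdot\|_j$ to $\|\cdot\|_{j+1}$, has norm at most $(CM^2)^n$. For small $V$ the series converges, and $\E_je^V=e^{\mathcal T_jV}$ on the torus by analyticity. For $j\geq1$ write $\mathcal T_jV=V+\mathcal N_j(V)$. By (\ref{contr}), the Lipschitz constant $\gamma$ of $\mathcal N_j$ on a ball around $0$ can be made as small as we wish, uniformly in $j$, by taking $h$ large and the ball small.

\smallskip\noindent{\it Step 2: the local part.}
For $j\geq1$ let $W^{(j)}=(W_1,\dots,W_4)$ be the single-site interactions
\[
\frac1{h^2R_j}\sum_\omega\bar\psi_\omega\psi_\omega\,,\quad
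\frac1{h^2}\sum_\omega\bar\psi_\omega\partial_t\psi_\omega\,,\quad
\frac1{h^2}\sum_\omega i\omega\bar\psi_\omega\partial_u\psi_\omega\,,\quad
\frac1{h^4}\bar\psi_+\psi_+\bar\psi_-\psi_-\,.
\]
We claim that, without changing its sum over $X$, a symmetric interaction $U$ can be rewritten as
\begin{equation}\label{loc}
f_j(U)+(\mathcal L_jU)\cdot W^{(j+1)}+\mathcal R_jU\,.
\end{equation}
Here $f_j(U)$ is a real constant per site, $\mathcal L_jU\in\R^4$, and $\mathcal R_jU$ is symmetric. The three maps are linear, and
\[
|f_j(U)|\leq R_j^{-2}\|U\|_j\,,\quad|\mathcal L_jU|\leq CM\|U\|_j\,,\quad
\|\mathcal R_jU\|_{j+1}\leq CM^{-1}\|U\|_j\,.
\]

The terms with $d(X)>R_{j+1}/4$ are put into $\mathcal R_jU$ unchanged. Their norm gains a factor $M^2e^{-(M-1)/4}$. In each other term we expand the fields around $x\in X$ by Taylor's formula, retain the monomials of total dimension at most $2$, and average over $x\in X$. The remainder consists of monomials of dimension at least $3$. Its norm at scale $j+1$ is at most $C(3+d(X)/R_j)^8M^{-3}|U_X|_j$. The exponential weight absorbs the polynomial, so the remainders contribute at most $CM^{-1}\|U\|_j$.

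Assign the retained monomials to the set $\{x\}$. They are a constant, quadratic terms with at most one derivative, and a multiple of $W_4$. By translation covariance, the quadratic terms with two different values of $\omega$ have the form $(-1)^uF(x)$, where $F$ has constant coefficients. In the sum over $x$, such an $F$ may be replaced by $-1/4$ times its second difference in $u$. Likewise, a total derivative $\partial(\bar\psi_\omega\psi_\omega)$ may be replaced by its difference from the symmetric lattice derivative. Both replacements produce integrals of monomials of dimension $3$, which we put into $\mathcal R_jU$. The two symmetries force the remaining terms to be a real constant and a real combination of the $W_i$. This proves (\ref{loc}). We now fix $M$ so that the above bounds give $\|\mathcal R_j\|\leq M^{-1/2}/4$.

\smallskip\noindent{\it Step 3: the flow.}
Let $U_1=\mathcal T_0V$, $\Lambda={\rm diag}(M,1,1,1)$ and $V_j=\kappa^{(j)}\cdot W^{(j)}+U_j$. Consider the equations
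\begin{equation}\label{flow}
\kappa^{(j)}=-\sum_{i\geq j}\Lambda^{j-i-1}\mathcal L_iU_i\,,\qquad
U_{j+1}=\mathcal R_jU_j+\mathcal N_j(V_j)\qquad(j\geq1)\,.
\end{equation}
The first implies $\kappa^{(j+1)}=\Lambda\kappa^{(j)}+\mathcal L_jU_j$. Hence $\mathcal T_jV_j$ equals $V_{j+1}$, up to the rewriting (\ref{loc}) and the constant $f_j(U_j)$.

Insert the first equation into the second. If $\gamma$ is small, depending on $M$, we obtain a contraction for $(U_j)_{j\geq2}$ in the norm $\sup_jM^{j/2}\|U_j\|_j$. The fixed point is Lipschitz continuous in $U_1$ and satisfies
\[
|\kappa^{(j)}|+\|U_j\|_j\leq C_MM^{-j/2}\|U_1\|_1\leq C_M'\,\delta M^{-j/2}\,.
\]
We define $\kappa=\kappa^{(1)}$ and $f=\sum_{j\geq1}f_j(U_j)$.

\smallskip\noindent{\it Step 4: the torus.}
Start from $\kappa\cdot W^{(1)}+\mathcal T_0V^\T$ and perform the same operations up to scale $j_*$. The term of $\mathcal T_j$ with label $X$ involves only subsets of $X$, and Step 2 alters only terms with $d(X)\leq R_{j+1}/4$. By induction, $U_j^\T$ is a version of $U_j$, and $\kappa^{(j)}$ and $f_j$ are the same as in the plane. The norm $b_j$ of the part of $U_j^\T$ with $d(X)>\ell$ satisfies
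\[
b_{j+1}\leq\tfrac14M^{-1/2}b_j+\gamma\big(b_j+C_M\delta M^{-j/2}\big)\,,
\]
so that $b_j=O(\delta M^{-j/2})$. Since $R_{j_*}$ is of order $L$, the whole interaction left at scale $j_*$ has $|V_{j_*}^\T|_{j_*}=O(\delta L^{-1/2})$. The same bound holds for $\beta L\sum_{j\geq j_*}|f_j|$. With $\E'$ denoting the integration over all scales $j\geq1$, we conclude that
\[
\E'\exp\big(\kappa\cdot W^{(1)}+\mathcal T_0V^\T\big)=e^{\beta Lf}\big(1+O(\delta L^{-1/2})\big)\,.
\]
This is (a) when $\kappa=0$. In case (b) both terms in the exponent have $|\cdot|_1$-norm $O(\delta L^2)$. Expanding the exponential gives (b), with $\Omega=\E'W_4$.

\smallskip\noindent{\it Step 5: proof of {\rm (c)}.}
We have $\|U_1-\E_0Q_p\|_1\leq C(\|V-Q_p\|_0+|p|^2)$, so it suffices to consider $U_1=\E_0Q_p$. Then $\|U_1\|_1\leq C_Mh^2|p|$, and omitting the $\mathcal N_j$ from (\ref{flow}) changes $\kappa$ by at most $C_M\gamma h^2|p|$.

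Evaluate the quadratic part of an interaction, per site, on $\psi_+=e^{iq\cdot x}$, $\bar\psi_+=e^{-iq\cdot x}$, $\psi_-=\bar\psi_-=0$. The resulting function of $q$ is unaffected by Step 2. Without the $\mathcal N_j$ it is therefore the same for all $V_j$. Its value and gradient at $q=0$ are bounded by $C\|V_j\|_j\to0$, and so they vanish. Thus $\kappa_1,\kappa_2,\kappa_3$ cancel the Taylor coefficients of the symbol of $Q_p$ at $k_0=0$, $k=\kf$. To first order in $p$, these are read off from
\[
p_1-(p_1+p_3)\,ik_0-(p_1+p_2+p_3)\,\eps(k)\,.
\]
Hence $(\kappa_1,\kappa_2,\kappa_3)=-h^2{\sf A}_0p+O(|p|^2)$, with an invertible matrix ${\sf A}_0$ that depends only on $M$. For small $\gamma$ this gives (c), with ${\sf A}=h^2{\sf A}_0$.
\end{proof}

\section{Bounds on Collisions}\label{sect:col}

We return to (\ref{ham}). Constants may now depend on $v$ and $V^\perp$, but not on $a$ and $r$. Note that $a\leq r\leq C/g$. Write $\x^\perp=ry$ and $h^\perp=-\Delta_y+V^\perp-e^\perp$. By the Feynman-Kac formula and the growth of $V^\perp$, the function $\phi(y)=e^{-2h^\perp}(y,y)^{1/2}$ is bounded and decreases faster than any power. If $\widetilde e>0$ is the gap of $h^\perp$, Schwarz's inequality gives, for $t\geq2$,
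\begin{equation}\label{perp}
e^{-th^\perp}(y,y')\leq\phi(y)\phi(y')\,,\quad
\big|e^{-th^\perp}(y,y')-b(y)b(y')\big|\leq e^{-\widetilde e(t-2)}\phi(y)\phi(y')\,.
\end{equation}
In particular, $e^{-th^\perp}1\leq C$ for all $t>0$.

Let $1/2\leq\tau\leq2$. We write $\langle\,\cdot\,\rangle$ for the integral over independent Brownian paths $(z_i,y_i)$ on $[0,\tau]$, with given starting points and generator $\partial_z^2+r^{-2}\Delta_y$. Each path carries the weight $\exp(-r^{-2}\int(V^\perp-e^\perp))$, so its mass is at most $C$. The interaction between paths $i$ and $j$ is denoted by $v_{ij}$.

\begin{lem}\label{lem:two}
For large $g$, and uniformly in the starting points,
\[
\big\langle e^{-\int v_{12}}\,;\ z_1(t)=z_2(t)\ \text{for some}\ t\leq\tau\big\rangle\leq Cg^{-1/3}\,.
\]
\end{lem}

\begin{proof}
Let $\mathfrak h=-2\partial_z^2+r^{-2}(h_1^\perp+h_2^\perp)+v_{12}$, with $z=z_2-z_1$. We first show that
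\begin{equation}\label{point}
\|F(z)\|^2_{L^2(\R^4)}\leq C\big(g^{-1}+|z|\big)\,(F,\mathfrak hF)\,.
\end{equation}
Scale to $r=1$, so that $a\leq1$, and write $F=b(y_1)b(y_2)\Phi$. The gap of $h^\perp$ and Poincar\'e's inequality yield a constant $\Phi_0$ with
\[
\int_{|z|\leq2R_v}\|F(z)-\Phi_0\,b\otimes b\|^2dz\leq C(F,\mathfrak hF)\,.
\]
Fix $|y_1|\leq1$. Let $\chi$ be a cutoff in $(y_2-y_1,z)\in\R^3$, equal to $1$ on the ball of radius $R_v$ and supported in the ball of radius $2R_v$. The variational principle for the scattering length \cite[App.~C]{LSSY} gives
\[
\int_{\R^3}\big(2|\nabla\Psi|^2+v_{12}|\Psi|^2\big)\geq8\pi a|\Phi_0|^2
\qquad\text{for }\Psi=\Phi_0+\chi(\Phi-\Phi_0)\,.
\]
Integrate over $y_1$. Since $b$ is locally bounded below, we get $a|\Phi_0|^2\leq C(F,\mathfrak hF)$. After undoing the scaling, it follows that $\|F(z')\|^2\leq Cg^{-1}(F,\mathfrak hF)$ for some $|z'|\leq Cr$. Now (\ref{point}) follows from $\|F(z)-F(z')\|^2\leq|z-z'|(F,\mathfrak hF)$.

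Put $t_0=g^{-1/3}$. A first meeting after time $\tau-t_0$ has weight at most $Ct_0$. By the strong Markov property it remains to bound $e^{-t_0\mathfrak h}1$ at $z=0$. The contribution of $1_{|z|>1}$ is at most $Ce^{-1/(Ct_0)}$. By (\ref{perp}) and the spectral theorem, $F=e^{-(t_0-2r^2)\mathfrak h}1_{|z|\leq1}$ has $(F,\mathfrak hF)\leq C/t_0$. Dropping $v_{12}$ during the remaining time $2r^2$, we find from (\ref{perp}) and (\ref{point}) that $e^{-2r^2\mathfrak h}F\leq C(gt_0)^{-1/2}$ at $z=0$.
\end{proof}

Let $\eta>0$ be small, and assume from now on that $g\geq\eta^{-3}$. The minimum of a Brownian motion on $[0,\tau]$ has a bounded density. For $z_1(0)\leq z_2(0)$, Lemma~\ref{lem:two} therefore implies
\begin{equation}\label{pair}
\big\langle e^{-\int v_{12}};\,\min_t(z_2-z_1)\leq10\eta\big\rangle\leq C\eta\,,\qquad
\big\langle e^{-\int v_{12}}\big\rangle\leq C\big(z_2(0)-z_1(0)+\eta\big)\,.
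\end{equation}

\medskip\noindent{\it The inserted length.}
Let $|s|\leq\eta/4$, $\sigma=1+s/2$ and $L_n=L-(n-N)s$. We describe $n\leq L$ particles on the ring of length $L_n$ by a list $(z_j,y_j)_{j\in\Z}$ with $z_j\leq z_{j+1}$, $z_{j+n}=z_j+L_n$ and $y_{j+n}=y_j$. Put
\begin{equation}\label{rod}
u_j=(z_j+js)/\sigma\,.
\end{equation}
Then $u_{j+n}=u_j+L$, for every $n$. If $s<0$, the $u_j$ need not be increasing.

On functions of lists, the Hamiltonian is the sum of the center of mass energy and an operator $H^{\rm rel}$ in the variables $z_{j+1}-z_j$ and $y_j$. The latter commutes with the relabeling $j\to j+1$. Let $H_m^{\rm rel}$ be its restriction to the subspace where relabeling acts as $e^{2\pi im/n}$. Bosonic wavefunctions are invariant under relabeling of the $(z_j,y_j)$. If we require invariance under relabeling of the $(u_j,y_j)$ instead, we obtain an operator $H'$ on a ring of length $L$, with total momentum $P'$. In the $m$-th momentum sector,
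\begin{equation}\label{sect}
H_m=\frac1n\Big(\frac{2\pi m}{L_n}\Big)^2+H_m^{\rm rel}\,,\qquad
H'_m=\frac1{\sigma^2n}\Big(\frac{2\pi m}{L}\Big)^2+H_m^{\rm rel}\,.
\end{equation}
The semigroups preserve positivity, so the lowest eigenvalue of $H^{\rm rel}$ is attained at $m=0$ and equals $E^1(n,L_n)$.

For odd $n-N$ we modify the definition of $H'$ by requiring a change of sign under relabeling. We shall use (\ref{sect}) only for even $n-N$. Define
\begin{equation}\label{defz}
\tau=\sigma^2(1+p_2)\,,\quad\mu=p_1+(1+p_2)\kf^2\,,\quad
Z_n(\xi)=\Tr e^{-\beta(\tau H'-\mu n)+i\xi P'}\,.
\end{equation}

\medskip\noindent{\it Bands.}
Each of the $\beta$ factors $e^{-(\tau H'-\mu n)}$ is a path integral, which we place in a \emph{slab} $[t,t+1]$. One passes from $u$ to $z$, runs the Brownian motions with the weight $\exp(\mu n-\sum\int v_{ij})$, sorts them at each time, and applies (\ref{rod}).

We say that there is a \emph{cut} at $j$ if $\min_{i>j}u_i-\max_{i\leq j}u_i>\eta$ throughout the slab. Then $z_{j+1}-z_j>\eta/2$, which exceeds the range of the interaction. The paths between two consecutive cuts form a \emph{block}. The \emph{distance} between consecutive blocks is the minimum over the slab of the above difference. If there is a cut, the weight is the product of the weights of the separate blocks, each without cuts, and of factors $1[{\rm distance}>\eta]$. We expand
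\begin{equation}\label{ie}
1[{\rm distance}>\eta]=1[{\rm distance}>0]-1[0<{\rm distance}\leq\eta]\,,
\end{equation}
and group together the blocks that are joined by the second term.

A group of at least two paths is called a \emph{band}. For a group consisting of one path, we split the transverse kernel into $b(y)b(y')$ and the remainder. The first part is called a \emph{free segment}; its longitudinal kernel is that of $T_p$. The second part counts as a band with one path. If there is no cut at all, or if the second term in (\ref{ie}) is chosen all around the ring, the paths form a single \emph{closed} band.

The \emph{region} of a band is the space-time set between $\min_ju_j$ and $\max_ju_j$. For a closed band it is the whole slab. The only constraint left within a slab is that the regions of the bands, the free segments, and all their periodic translates are disjoint. The \emph{hull} $I$ of a region or path is the interval of those integers $k$ for which it visits $[k-1/2,k+1/2]$.

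\begin{lem}\label{lem:band}
Let $A>0$, and put $\delta=\eta^{19/20}$. For small $\eta$, the following holds for all $n$ and all initial lists. The integral of $e^{A(n+|I|)}$ against the absolute weight of the bands with $n$ paths is at most $\delta$. Closed bands with $n\leq L$ are included.
\end{lem}

\begin{proof}
Consider first a block with $n\geq2$. Let $B_1,\dots,B_n$ be the unsorted $z$-paths, numbered by their initial order, and let $D_i=\sup_t|B_i(t)-B_i(0)|$. Sorting does not increase the number of paths that visit a given level. An interval in the block that no $u_j$ visits has length at most $\eta$, since there would otherwise be a cut. Hence
\begin{equation}\label{hull}
|I|\leq3\sum_iD_i+2n\,.
\end{equation}

Call $j$ \emph{closing} if $z_{j+1}-z_j\leq10\eta$ at some time. As there is no cut at $j$, there are $i\leq j<i'$ and a time at which $z_{i'}-z_i\leq2\eta(i'-i)$. At least $4/5$ of the indices in $[i,i')$ are then closing. These intervals cover $\{1,\dots,n-1\}$, and a minimal subcover contains no index more than twice. So at least $n/5$ indices are closing.

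Let $d\leq1\leq D$. Call $k$ \emph{tight} if $\min_t(B_{k+1}-B_k)\leq10\eta$, and \emph{short} if $B_{k+1}(0)-B_k(0)\leq d$. If $j$ is closing, then $B_{i'}-B_i\leq10\eta$ at some time, for some $i\leq j<i'$. Hence some $k\in[i,i')$ is tight, and $B_{i'}(0)-B_i(0)\leq D_i+D_{i'}+1$. It follows that $B_j(0)$ lies within $3D$ of $B_k(0)$ for a tight $k$, or within $3D_l$ of $B_l(0)$ for an $l$ with $D_l>D$. The points $B_j(0)$ with $j$ not short are separated by $d$. Therefore
\begin{equation}\label{count}
\frac n5\leq Y:=\#\{\text{short}\}+\frac{7D}d\,\#\{\text{tight}\}+\frac7d\sum_lD_l1_{D_l>D}\,.
\end{equation}

Let $A'$ be arbitrary. To bound $\langle e^{A'Y-\sum\int v_{ij}}\rangle$, keep only the interactions $v_{k,k+1}$. Divide the pairs $(k,k+1)$ into at most three classes of disjoint pairs. Apply H\"older's inequality with exponent $4$ to these classes and to the last term of $Y$. By (\ref{pair}), each pair gives at most
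\[
C+Ce^{4A'}(d+\eta)+Ce^{4A'(1+7D/d)}\eta\,,
\]
and in the last term each path gives $\langle\exp(28A'd^{-1}D_l1_{D_l>D})\rangle$. Choose first $d$ small, then $D$ large, then $\eta$ small. All these numbers are then bounded independently of $A'$. By (\ref{count}), the mass of the block is at most $(Ce^{-A'/5})^n$.

The mass is also at most $C^n\eta$, since some index is tight. By (\ref{hull}), the integral of $e^{100(A+1)(n+|I|)}$ is at most $C_A^n$. Interpolate these three bounds with the weights $1/100$, $98/100$ and $1/100$, and take $A'$ large. The integral of $e^{(A+1)(n+|I|)}$ over the block is then at most $\eta^{0.98}$. For a closed band without cuts the same argument applies to the periodic list, with all counting done per period. This is the case in which three classes may be needed.

Now consider a band with $n\geq2$ that is made of blocks. Its hull is covered by theirs. Within each maximal run of one-path blocks, we pair off neighbors. Such a pair has distance in $(0,\eta]$ and thus mass at most $C\eta$. With the exponential factor it contributes at most $C_A\eta^{0.98}$. If there are altogether $k\geq1$ pairs and larger blocks, at most $k+1$ paths remain, and each contributes $C_A$. The additional factor $e^n$ pays for the at most $2^n$ divisions into blocks. Finally, $(C_A\eta^{0.98})^k\leq\delta/2$ for small $\eta$. For $n=1$ the claim follows from (\ref{perp}), since $r\leq C\eta^3$.
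\end{proof}

\section{Fermionic Representation}\label{sect:rep}

\begin{lem}\label{lem:rep}
Let $\eta$ be small, $g\geq\eta^{-3}$ and $\delta=\eta^{19/20}$. There is a symmetric interaction $V=V(p,s)$, continuous in $(p,s)$ and independent of the torus, which has versions $V^\T$ such that
\[
\|V-Q_p\|_0\leq C\delta\,,\qquad\|V^\T-Q_p\|_0\leq C\delta\,.
\]
For $n\leq L$, the trace $Z_n(\xi)$ is the coefficient of $e^{i\theta n}$ in
\begin{equation}\label{rep}
\ZF(\theta,\xi)\,\det(1+p_3S)^{-1}\,\E\,e^{V^\T}\,.
\end{equation}
\end{lem}

\begin{proof}
We sum over configurations of bands and free segments with any number of paths. Only closed bands with more than $L$ paths are omitted, which does not affect $n\leq L$.

\smallskip\noindent{\it Step 1: loops.}
The ends of the paths in one slab must agree, as an ordered list, with the starting points in the next. Call two points of a list \emph{inverted} if the one with the larger label has the smaller $u$. Since the regions are disjoint, inverted points belong to the same band. The two lists agree if and only if they agree as sets and have the same inverted pairs. The last condition involves only bands that share an endpoint.

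Following the paths through the slabs, we obtain loops on the torus. Give each loop a factor $-1$, a factor $-e^{i\theta}$ for each winding in time, and a factor $(-1)^{N-1}$ for each winding in space. If the list closes up after $m$ relabelings, the product of these factors is $e^{i\theta n}(-1)^{m(n-1)}(-1)^{m(N-1)}$. This is the factor required in $e^{i\theta n}Z_n(\xi)$.

Fix the bands. We may now drop the requirement that free segments avoid \emph{each other}, by the argument of Karlin and McGregor \cite{KM}. Indeed, exchanging two free segments after their first meeting in a slab changes the number of loops by one, and it preserves all other factors and constraints.

\smallskip\noindent{\it Step 2: summation over the free segments.}
Let $T^{\rm B}$ be $T_p$ restricted to the paths that avoid the bands. Along a loop, the end of a band path is joined to the next band path in one of three ways: directly, by one free segment, or by at least two. In the second case we call the segment a \emph{link}. In the third case we call the first and last segments \emph{stubs}.

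Band paths and links form closed chains and open chains. An open chain from $(u',y')$ to $(u,y)$, together with its stubs, acts as a rank one operator $|f_i\rangle\langle f_i'|$. Here $f_i=b(y)T^{\rm B}(\cdot,u)$ and $f_i'=b(y')T^{\rm B}(u',\cdot)$. The sum over all remaining free segments is the Fredholm series for the coefficient of $\prod_i\alpha_i$ in $\det(1-T^{\rm B}-\sum_i\alpha_i|f_i\rangle\langle f'_i|)$. Multiply this operator on the right by $1+p_3S$, and put $\psi'=(1+p_3S)\psi$. By (\ref{defq}) and (\ref{gauss}), the sum equals
\begin{equation}\label{vert}
\frac{\ZF}{\det(1+p_3S)}\;\E\Big[e^{\bar\psi Q_p\psi}\,e^{-\bar\psi(T_p-T^{\rm B})\psi'}\prod_i\bar\psi(f_i)\psi'(f'_i)\Big]\,.
\end{equation}

Expand the second exponential. Its terms are integrals over paths that touch a band, which we call \emph{ghosts}. Split each ghost according to whether it first touches a band in the first or in the second half of its slab, and according to the hulls $I_1,I_2$ of its two halves. Conditioning on the midpoint $w$ writes each piece as $\int\bar\psi(f_w)\psi'(f'_w)\,dw$, where
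\[
\int\|f_w\|_2\|f'_w\|_2\,dw\leq Ce^{-(|I_1|^2+|I_2|^2)/C}\,.
\]
Split the links and stubs according to their hulls as well. They obey analogous Gaussian bounds.

A \emph{diagram} is a collection of bands, links, stubs and ghosts with specified hulls. Its \emph{support} is the union of the sets $\{t,t+1\}\times I$, where $[t,t+1]$ is the slab and $I$ the hull of an object. Every constraint and every weight involves only objects with overlapping supports, and each open chain is even in the fields. The value of a diagram therefore factorizes over the connected components of its support. Each component contains a band. Let $\mathcal K(X)$ be the sum and integral of all diagrams with connected support $X$.

\smallskip\noindent{\it Step 3: bounds.}
We claim that, for any given $A$ and small $\eta$,
\begin{equation}\label{act}
|\mathcal K(X)|_0\leq\delta e^{-A|X|}\,.
\end{equation}
Since $|X|\leq2\sum|I|$, it suffices to give each object an additional factor $e^{2(A+3)|I|}$ and to bound the resulting sum of norms by $\delta e^{3|X|}$.

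The sum over the ghosts is at most $\exp(C_A\sum_{\rm bands}|I|)$. Up to a factor $C_A$ each, a link is bounded by a Markov kernel, an outgoing stub by $1$, and an incoming stub by Lebesgue measure in $u$ times a probability measure in $y$. At most two links or stubs are attached to each band path. All these factors are thus absorbed by a factor $e^{A'(n+|I|)}$ for each band, with $A'$ depending on $A$.

Suppose that $X$ omits some time. Starting there, we integrate one slab after another. The starting points of the bands in the slab $[t,t+1]$ are ends of earlier band paths or links, together with $k$ new points that come from incoming stubs. The new points are unordered and lie in the set $X_t$ of cells of $X$ at time $t$. They contribute at most $\sum_k|X_t|^k/k!=e^{|X_t|}$. By Step 1, the order of the resulting list is determined. A list of $n$ points has at most $2^n$ divisions into bands, and each end of a band path has three possible continuations. We absorb these choices by increasing $A'$. By Lemma~\ref{lem:band}, each band then contributes at most $\delta$, whatever its starting points. The total is at most $\delta e^{|X|}$.

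On the torus it can happen that $X$ contains all times. Then $\beta\leq|X|$, and we sum over the position of a slab with the smallest number $n_0$ of band paths and links. In this slab we drop the interaction and replace the kernels by their suprema over the starting points. The $z$-coordinate of each starting point varies in an interval of length $CL$. By (\ref{perp}) and (\ref{hull}), the integral of these suprema over the ordered endpoints, summed over the divisions into bands and links, is at most $(C_{A'}L)^{n_0}$. The other slabs contain at least $(\beta-1)n_0/3$ band paths. For large $L$, a further factor $e$ for each of these pays for $(2C_{A'}L)^{n_0}$. We can therefore sum over $n_0$ and integrate the other slabs as before. The total is at most $2|X|\delta e^{|X|}$, and (\ref{act}) follows.

\smallskip\noindent{\it Step 4: continuity.}
Step 3 leaves room for an additional factor $2$ per path. So $\mathcal K(X)$ is a uniform limit of sums over finitely many types of diagrams. For each type, the integration slab by slab represents its contribution as the integral of a bounded function of the new points and the Brownian increments. The measure is finite and independent of $(p,s)$.

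The paths depend continuously on $(p,s)$. The conditions defining cuts, hulls, order and disjointness are almost surely locally constant. Indeed, ties at a fixed time have probability zero, and Brownian paths that reach the boundary of such a condition cross it at once. The Feynman-Kac factors are measurable functions of the starting points, whose laws have bounded densities. By Lusin's theorem they are continuous in measure when these points move. They are also continuous in measure in $\tau$: they are monotone in $\tau$ up to a factor $e^{C\tau/r^2}$, and their mean is given by a continuous semigroup. By dominated convergence, $\mathcal K(X)$ is continuous in the norm $|\cdot|_0$.

\smallskip\noindent{\it Step 5: the logarithm.}
The sum of all diagrams is the partition function of a gas of connected, mutually non-adjacent sets with activities $\mathcal K(X)$. Since $|\E F|\leq|F|_0$, it may be taken inside the expectation in (\ref{vert}). Fix $A$ large. By (\ref{act}), the cluster expansion \cite{KP,U} converges absolutely. Its bounds involve only the norms of the activities, so it is valid in our commutative algebra. It writes the partition function as $\exp\sum_XV'_X$, where $V'_X$ collects the clusters with union $X$, and $\sum_{X\ni0}e^{|X|}|V'_X|_0\leq C\delta$.

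We put $V^\T=Q_p+V'$, and define $V$ by the same formulas on $\Z^2$. Diagrams and clusters with $d(X)\leq\ell$ lift to the plane, so $V^\T$ is a version of $V$. In the plane all kernels are real, and the construction is covariant under $u\to-u$ with reversal of the labels. Hence $V$ is symmetric.
\end{proof}

\section{Choice of the Parameters}\label{sect:par}

We recall the low-lying states of the free Fermi gas with the momenta allowed by (\ref{bc}). Let $E_{\rm F}=\sum_{|k|<\kf}\eps(k)$. A state with $n=N+\nu$ particles is obtained by moving the two Fermi points outwards by $a_\pm$ places, with $a_++a_-=\nu$, and by exciting the two edges according to partitions of integers $m_\pm$. Summing over the occupied momenta gives
\begin{align}\label{fe}
\sum\eps(k)-E_{\rm F}&=\frac{\pi^2}L\big(a_+^2+a_-^2+2m_++2m_-\big)+O(L^{-2})\,,\\
\sum k&=\frac{2\pi}L\Big(\frac{a_+-a_-}2\,n+m_+-m_-\Big)\,.\label{fp}
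\end{align}
The error in (\ref{fe}) is polynomial in the labels, and $|\eps(k)|\geq\kf\big||k|-\kf\big|$ for all $k$. For $\beta$ of order $L$, traces and thermal averages can therefore be computed from the leading term, with errors $O(1/L)$. Also $|\ZF|\leq C_\lambda e^{-\beta E_{\rm F}}$.

\begin{lem}\label{lem:tune}
If $\eta$ is small and $g$ is sufficiently large, depending on $\eta$, there are $|p|\leq C\delta$ and $|s|\leq\eta/4$ with $\kappa(V(p,s))=0$.
\end{lem}

\begin{proof}
Let $C_1$ be large. By Lemmas~\ref{lem:rg}(c) and~\ref{lem:rep}, we have $|(\kappa_1,\kappa_2,\kappa_3)+{\sf A}p|<|{\sf A}p|$ on the boundary of the set $\{|{\sf A}p|\leq C_1\delta\}$, for all $s$. The map $p\mapsto(\kappa_1,\kappa_2,\kappa_3)$ thus has nonzero degree on this set. By the continuation principle \cite{LS}, there is a connected set of its zeros $(p,s)$ that joins $s=-\eta/4$ to $s=\eta/4$. It suffices to show that $\kappa_4$ has opposite signs at the two ends.

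For this purpose we evaluate $Z_n$ in two ways on an auxiliary torus, with $\xi=0$ and $\beta=L=2\lfloor\eta^{-1/8}\rfloor$. This is permitted because $\kappa$ does not depend on the torus. With this choice, $\delta L^{-1/2}+\delta^2L^4=o(\eta)$. Let $n=N+\nu$ with $\nu\in\{-1,0,1,2\}$, and let $\ZF_n$ be the free trace, which is comparable to $e^{-\beta E_{\rm F}}$. At a zero of $(\kappa_1,\kappa_2,\kappa_3)$, Lemma~\ref{lem:rg}(b) and (\ref{rep}) give
\begin{equation}\label{cal1}
Z_n/\ZF_n=e^{\beta Lf}-\kappa_4\,\Omega_\nu+o(\eta)\,,
\end{equation}
where $\Omega_\nu$ depends only on $L$ and $\nu$.

On the other hand, let $g\to\infty$ at fixed $\eta$. The paths on which two $z$-coordinates meet give a vanishing contribution to $Z_n$. This follows from Lemma~\ref{lem:two} in a slab where they meet, and from the pointwise bound (\ref{perp}) in another slab. The paths that come within the range of the interaction without meeting also give a vanishing contribution. On all other paths the interaction is zero, and the transverse factor tends to $1$. The convergence is uniform in $a$, $r$, $p$ and $s$. For large $g$ we may thus replace $Z_n$ by the trace for impenetrable bosons in one dimension, with an error at most $\eta^2\ZF_n$.

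The states of impenetrable bosons are those of free fermions \cite{G}. With $\mathcal E=\sum k^2$ and $P=\sum k$, the eigenvalues of $H'$ become
\[
(L/L_n)^2\big(\mathcal E-P^2/n\big)+\sigma^{-2}P^2/n\,.
\]
To first order in $p$ and $s$, the exponent $\beta(\tau H'-\mu n)$ exceeds its free value by
\[
L(\tau-1)\mathcal E+2\nu s\,\mathcal E-sLP^2/n-L(\mu-\kf^2)n\,.
\]
The terms of higher order contribute $O(\delta^2L^4)$ to $Z_n/\ZF_n$. We insert (\ref{fe}), (\ref{fp}) and $\mathcal E=\sum\eps(k)+\kf^2n$, and obtain
\begin{equation}\label{cal2}
Z_n/\ZF_n=A_0+A_1\nu-\frac{\pi^2}2\Big[(\tau-1)(\nu^2+D_\nu)+s(\nu^2-D_\nu)\Big]+o(\eta)\,.
\end{equation}
Here $A_0$ and $A_1$ do not depend on $\nu$, and $D_\nu$ is the mean of $l^2$ with the weights $e^{-\pi^2l^2/2}$ on the integers $l\equiv\nu$ mod $2$.

The number $D_\nu$ depends only on the parity of $\nu$, and $D_0<1<D_1$. The functions $1$, $\nu$, $\nu^2$ and $D_\nu$ on $\{-1,0,1,2\}$ are therefore linearly independent. Let $\mathcal D$ be the linear functional that annihilates $1$, $\nu$ and $\nu^2+D_\nu$, and maps $\nu^2-D_\nu$ to $1$. Comparison of (\ref{cal1}) and (\ref{cal2}) gives
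\[
\kappa_4\,\mathcal D\Omega=\pi^2s/2+o(\eta)\,.
\]
Since $\mathcal D\Omega$ does not depend on $(p,s)$, the signs of $\kappa_4$ at $s=\pm\eta/4$ are opposite.
\end{proof}

\section{Estimates on Eigenvalues}\label{sect:ev}

Fix a small $\eta$. Let $\gamma_0$ be twice a threshold for $g/\rho$ above which Lemma~\ref{lem:tune} applies. Choose $p$ and $s$ as in that lemma; they do not depend on $N$. In this section $o(\cdot)$ refers to $N\to\infty$, and is uniform in $a$, $r$ and the density. Define
\[
\mathcal H=L\big(\tau H'-\mu n+Lf-E_{\rm F}\big)\,.
\]
By Lemma~\ref{lem:rg}(a), the expression (\ref{rep}) equals $e^{\beta Lf}\big(\ZF+o(e^{-\beta E_{\rm F}})\big)$, uniformly in $\theta$ and $\xi$. Take Fourier coefficients in $\theta$ and in $\xi\in\Z/L\Z$. For $n-N\in\{0,\pm2\}$, the trace of $e^{-(\beta/L)\mathcal H}$ then differs by $o(1)$ from the corresponding free trace. This holds on the whole $n$-particle space, and also on each \emph{class}, by which we mean a sum of the sectors (\ref{sect}) with $m$ fixed modulo $L$.

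The limit $\lambda>0$ of $\beta/L$ is arbitrary. We apply the continuity theorem for Laplace transforms along any sequence of admissible parameters. It shows that the eigenvalues of $\mathcal H$ converge, with their multiplicities, to
\begin{equation}\label{lim}
\pi^2\big(a_+^2+a_-^2+2m_++2m_-\big)\,,
\end{equation}
in the classes prescribed by (\ref{fp}).

\medskip\noindent{\it The spectrum.}
Let $n=N$, so that $a_+=-a_-=J$. The operator $H_m^{\rm rel}$ depends only on $m$ modulo $N$. By (\ref{sect}),
\begin{equation}\label{boost}
\mathcal H_{m+JN}=\mathcal H_m+2\pi^2(1+p_2)\big(J^2+2Jm/N\big)\,.
\end{equation}
The lowest eigenvalues in the classes of $N$ and of $0$ thus differ by exactly $2\pi^2(1+p_2)$. By (\ref{lim}) this difference tends to $2\pi^2$. Hence $p_2=0$, that is, $\tau=\sigma^2$.

By (\ref{boost}), the trace over the class of a fixed $m$ is the trace over the sector $m$ times an explicit sum over even $J$. The same sum occurs for free fermions. Dividing by it, we see that the $k$-th eigenvalue of $\mathcal H_m$ tends to $2\pi^2w_k(m)$. We return to $H$ by means of (\ref{sect}) and obtain
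\[
E^k(N,L;JN+m)-E^1(N,L)=\frac{2\pi^2}{\sigma^2L}\big(\sigma^2J^2+w_k(m)+o(1)\big)\,.
\]
This is (\ref{spec}), with $c$ and $K$ replaced by
\begin{equation}\label{ctil}
\tilde c=\pi/\sigma^2\,,\qquad\tilde K=\sigma^2=2\pi\rho/\tilde c\,.
\end{equation}

The total trace of $e^{-\mathcal H}$ tends to the sum of the limits of the traces over the individual sectors. If $B$ is large, the sectors other than $JN+m$ with $|J|,|m|\leq B$ therefore contribute arbitrarily little. In particular, they contain no eigenvalue of $\mathcal H$ below a given bound. By (\ref{sect}), $H_m-E^1\geq\frac12(H'_m-E^1)$ for all $m$. This gives Theorem~\ref{thm2}(b), again with $\tilde c$ in place of $c$.

The lowest eigenvalue of $\mathcal H$ tends to zero, so
\[
\tau E^1(N,L)=\mu N-Lf+E_{\rm F}+o(1/L)\,.
\]
A direct summation gives $E_{\rm F}=-\pi^2L/12-\pi^2/(6L)$. The terms proportional to $L$ add up to $\tau Le(\rho)$, by the definition of $e$. We thus obtain (\ref{cas}) with $\tilde c$.

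\medskip\noindent{\it The speed of sound.}
It remains to show that $e\in C^2$ and $\tilde c=c$. Let $n=N+\nu$ with $\nu=\pm2$, and put $\rho_\nu=n/L_n$. The lowest eigenvalues in (\ref{lim}) give
\begin{equation}\label{add}
\tau\big(E^1(n,L_n)-E^1(N,L)\big)=\mu\nu+\frac{\pi^2\nu^2}{2L}+o(1/L)\,.
\end{equation}

For this $n$, the lowest eigenvalue of $\mathcal H$ in the class of $m=1$ lies $2\pi^2+o(1)$ above the ground state. It belongs to the sector $m=1$ itself. Indeed, in the other sectors of the class the center of mass alone contributes at least $8\pi^2+o(1)$. Hence
\[
E^1(n,L_n;1)-E^1(n,L_n)=2\pi\tilde c(\rho)/L+o(1/L)\,.
\]
The results already proved are uniform in the density, so they apply at $\rho_\nu$. It follows that $\tilde c(\rho_\nu)=\tilde c(\rho)+o(1)$. The two finite-size terms from (\ref{cas}) therefore cancel in (\ref{add}), and the left side may be replaced by $\tau(L_ne(\rho_\nu)-Le(\rho))$.

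Now $x:=\rho_\nu-\rho=\nu\sigma/L_n$. With $e_1=(\mu/\tau+s\,e(\rho))/\sigma$, equation (\ref{add}) becomes
\begin{equation}\label{tay}
e(\rho+x)=e(\rho)+e_1x+\frac{\tilde c^2}{4\rho}\,x^2\big(1+o(1)\big)\,.
\end{equation}
So far $x$ runs through two sequences, one of each sign, in which the ratios of consecutive terms tend to $1$. By convexity, $(e(\rho+x)-e(\rho))/x$ is monotone in $x$. Hence (\ref{tay}) holds for all $x\to0$, locally uniformly in $\rho$.

The second difference quotients of $e$ are continuous in $\rho$, and by (\ref{tay}) they converge locally uniformly to $\tilde c^2/(2\rho)$. Thus $e\in C^2$ and $2\rho e''=\tilde c^2>0$. This shows that $\tilde c=c$ and $\tilde K=K$, and completes the proof of Theorems~\ref{thm1} and~\ref{thm2}. Since $|s|\leq\eta/4$, and $\eta$ can be taken arbitrarily small for large $g/\rho$, (\ref{ctil}) also gives $K\to1$ as $g/\rho\to\infty$.

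\begin{proof}[Proof of Corollary~\ref{cor1}]
Put $F_N(r)=L\big(E^k(N,L)-E^1(N,L)\big)$ with $L=N/\rho$, and let $F_N(0)>0$ be the same quantity for $H_{\rm 1d}$. For fixed $N$, $L$, $k$ and $g$, we have $E^k(N,L)\to E^k_{\rm 1d}(N,L)$ as $r\to0$. This is Corollary~1 of \cite{SY}, in the periodic setting described in Section~2 of that paper. Hence $F_N(r)\to F_N(0)$ for each $N$.

By Theorem~\ref{thm2}, $F_N(r)$ converges as $N\to\infty$, uniformly for small $r>0$, to a limit that is bounded away from zero. The sequence is thus uniformly Cauchy in $N$, and this property extends to $r=0$. It follows that $F_N(r)\to F_N(0)$ uniformly in $N$, and that $\inf_NF_N(0)>0$.
\end{proof}

\end{document}
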